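\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\title[Direct squares and homological stability]{A finitely presented group isomorphic to its square, and the stability conjectures for $\Aut(G^n)$ and $\Aut(G^{*n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a nontrivial finitely presented group isomorphic to its direct square. More generally, every computable pseudogroup on a profinite set is realized by the direct factors of a finitely presented group and the isomorphisms between them. We use this to disprove the conjecture that $\Aut(G^n)$ satisfies homological stability for every finitely generated $G$. We prove that conjecture, with a uniform range, when $G$ is a finite product of directly indecomposable groups. We also prove the Hatcher--Wahl conjecture on $\Aut(G^{*n})$ for all finitely generated $G$.
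\end{abstract}

\maketitle

\section{Introduction}

Gandini and Wahl \cite{GW} start from two conjectures, due to Hatcher--Wahl \cite[Conjecture 1.4]{HW} and Randal-Williams--Wahl \cite{RW}. They say that for every finitely generated group $G$, the stabilization maps
\[\Aut(G^{*n})\to\Aut(G^{*(n+1)})\qquad\text{and}\qquad \Aut(G^n)\to\Aut(G^{n+1})\]
induce isomorphisms on $H_i(-;\Z)$ for $n\gg i$. The first was known when $G$ has no free factor $\Z$ \cite{CDG} and for certain $3$-manifold groups, including $\Z$ \cite{HW}. The second was known for abelian groups, for certain centerless groups and for right-angled Artin groups; see \cite{GW}. We settle both.

Direct products have no Grushko theorem, so the second conjecture leads to the question of how wild direct decompositions can be. Tyrer Jones \cite{TJ} and Meier \cite{Me} constructed nontrivial finitely generated groups with $G\cong G\times G$, and Chifan, Drimbe and Ioana \cite{CDI} recently found one with property (T). Baumslag and Miller \cite{BM} constructed a nontrivial finitely presented group that maps onto its square. Whether a nontrivial finitely presented group can be isomorphic to its square is Problem (FP2) of \cite{BMS}. The case $d=1$ of our first theorem answers it.

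\begin{Th}\label{A}
For every $d\ge1$ there is a nontrivial finitely presented group $G$ such that, for $m,n\ge 1$, we have $G^m\cong G^n$ if and only if $m\equiv n\pmod d$.
\end{Th}

\begin{Th}\label{B}
There is a finitely presented group $G$ such that, for all $i\ge1$ and $n\ge1$, the cokernel of $H_i(\Aut(G^n);\Z)\to H_i(\Aut(G^{n+1});\Z)$ has infinite rank.
\end{Th}

As usual, stability refers to these maps; we do not determine the abstract isomorphism types of the homology groups. The next theorem shows that stability can fail only if there is no finite decomposition into indecomposables.

\begin{Th}\label{C}
Let $A$ be any group, and let $X$ be a finitely generated group that is a finite direct product of directly indecomposable groups. Then
\[H_i(\Aut(A\times X^n);\Z)\to H_i(\Aut(A\times X^{n+1});\Z)\]
is surjective for $n\ge 2i+2$ and bijective for $n\ge2i+3$.
\end{Th}

A finitely generated group violating this hypothesis has decompositions with arbitrarily many nontrivial perfect factors. So Theorem~\ref{C} covers all finitely generated linear, hyperbolic and residually solvable groups. The decomposition need not be unique, and the center is arbitrary.

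\begin{Th}\label{D}
For all finitely generated groups $A$ and $X$, the map
\[H_i(\Aut(A*X^{*n});\Z)\to H_i(\Aut(A*X^{*(n+1)});\Z)\]
is surjective for $n\ge2i+1$ and bijective for $n\ge2i+2$.
\end{Th}

Theorems~\ref{A} and \ref{B} come from a realization theorem. A \emph{computable profinite set} $\Omega$ is the inverse limit of a computable sequence of surjections of nonempty finite sets. Let $\cP=(\beta_k)_{k\ge1}$ be a sequence of homeomorphisms between clopen subsets of $\Omega$. Call it \emph{computable} if the domain of $\beta_k$, and the image of any clopen subset of that domain, can be computed uniformly in $k$. Write $[n]=\{1,\dots,n\}$. A \emph{$\cP$-map} is a homeomorphism between clopen subsets of $\Omega\times[m]$ and $\Omega\times[n]$ that is locally of the form $(x,i)\mapsto(\beta x,j)$, where $\beta$ is a possibly empty composite of maps $\beta_k^{\pm1}$.

\begin{Th}\label{E}
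For computable $\Omega$ and $\cP$ there is a finitely presented group $G$ with the following properties.
\begin{enumerate}
\item For each $n$ there is an order isomorphism $U\mapsto G(U)$ from the clopen subsets of $\Omega\times[n]$ onto the direct factors of $G^n$. It satisfies $G(U\sqcup V)=G(U)\times G(V)$ and $G(\bigsqcup_iU_i\times\{i\})=\prod_iG(U_i)$.
\item The homeomorphisms $U\to V$ induced, through Stone duality, by isomorphisms $G(U)\to G(V)$ are exactly the $\cP$-maps.
\end{enumerate}
\end{Th}

\begin{proof}[Proof of Theorem~\ref{A}]
Take $\Omega=\{0,\dots,d\}^{\mathbb N}$, and let $\cP$ consist of the maps that prepend a letter. There is a $\cP$-map $\Omega\times[d+1]\to\Omega$, so $G^{d+1}\cong G$. Conversely, the number of pieces in a partition of a clopen set into cylinders is well defined modulo $d$, and $\cP$-maps preserve it.
\end{proof}

Here is the idea behind Theorem~\ref{E}. Take a recursively presented group $B$ that splits along every clopen set. A group generated by copies of $B$ splits in the same way, modulo its center, provided that each \emph{pair} of copies satisfies certain commutation relations. Higman's embedding theorem imposes these relations on two copies by finitely many relations, but it adds generators that destroy the splitting. We use three copies and one Higman embedding for each pair. We then set the added generators equal to words involving all three copies. To control the result we localize at a point of $\Omega$. There the commutation relations disappear, leaving a nonpositively curved complex of groups.

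\section{Proof of the realization theorem}

\subsection{Two tools}
We use Higman's theorem \cite{Hi} in the following form \cite[Theorem 2.2]{Ch}.

\smallskip\noindent\textbf{(H)} \emph{A torsion-free group with a countably generated recursive presentation embeds in a torsion-free finitely presented group, and the images of the generators are computable.}

\begin{lem}\label{triangle}
Let $e\mapsto e^\pm$ be two embeddings of a group $E$ in a group $M$, with images $E^\pm$. Let $\mathcal R\subset M^3$ be a finite set containing $(1,1,1)$. Let $P$ be the quotient of the free product of copies $M^{(i)}$, $i\in\Z/3$, by the relations
\[(e^-)^{(i)}=(e^+)^{(i+1)}\quad(e\in E),\qquad \rho_0^{(0)}\rho_1^{(1)}\rho_2^{(2)}=1\quad(\rho\in\mathcal R).\]
Let $\mathcal L_i$ be the bipartite graph on $M/E^+\sqcup M/E^-$ with an edge from $hE^+$ to $h\rho_iE^-$ for each $(h,\rho)\in M\times\mathcal R$. Suppose that no $\mathcal L_i$ has a cycle of length $2$ or $4$.

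Then the $M^{(i)}$ embed in $P$, and $P$ acts on a complete CAT(0) complex of triangles. Cell stabilizers fix their cells pointwise, and triangles have trivial stabilizers. The quotient of the $1$-skeleton is the cycle of groups with vertex groups $M^{(i)}$ and edge groups $E$.
\end{lem}

\begin{proof}
For each $\rho$, attach to this cycle of groups a Euclidean equilateral triangle with trivial group, along the loop that reads $\rho_i$ at the $i$th vertex. The resulting complex of groups has fundamental group $P$, since the triple $(1,1,1)$ kills the stable letter. The link in the local development at the $i$th vertex is $\mathcal L_i$, with edges of length $\pi/3$. Its cycles have length at least $2\pi$, so the complex of groups is nonpositively curved. Such a complex is developable, with CAT(0) universal development \cite[Theorem III.$\mathcal C$.4.17]{BH}.
\end{proof}

\subsection{The construction}
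We may assume that the $\beta_k$ are homeomorphisms of all of $\Omega$. Indeed, on $\Omega\times[2]$ consider the swap of the two sheets, and the involutions that exchange $(x,1)$ with $(\beta_kx,2)$ and fix all other points. If $G$ realizes this system, then its direct factor $G(\Omega\times\{1\})$ is finitely presented and realizes $\cP$.

So a free group $\Gamma$ with basis $\gamma_1,\gamma_2,\dots$ acts computably on $\Omega$. Embed $\Gamma$ in the free group $\Delta=F(a,b)$ by $\gamma_k\mapsto b^kab^{-k}$. We shall construct groups $B,E,A,M,P$, each with an action of $\Gamma$ by automorphisms, written $\gamma\cdot g$. An element is \emph{fixed} if $\Gamma$ fixes it.

\subsubsection*{Step 1: a group that splits along clopen sets}
Enumerate the clopen sets computably as $U_0=\Omega,U_1,\dots$, and the primes as $p_0=2,p_1,\dots$. For $\gamma\in\Gamma$ let $T_\gamma=\bigoplus_{j\ge0}\langle z_{\gamma,j}\rangle$, where $z_{\gamma,j}$ has order $p_j$. Let $\Phi$ be the free product of $\Delta$, an infinite cyclic group $\langle v\rangle$, and all the $T_\gamma$. Let $\Gamma$ act on $\Phi$ by fixing $\Delta$ pointwise and by
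\[\gamma\cdot v=v\gamma,\qquad \gamma\cdot z_{\gamma',j}=z_{\gamma\gamma',j}.\]
Let $I$ be the set of symbols $f_U$ with $f\in\Phi$ and $U$ clopen. Let $B$ have generating set $I$ and relations
\begin{gather*}
(fg)_U=f_Ug_U,\qquad\qquad (z_{\gamma,j})_U=1\ \text{ if }U\cap\gamma U_j=\emptyset,\\
f_{U\cup V}=f_Uf_V\ \text{ and }\ [f_U,g_V]=1\ \text{ if }U\cap V=\emptyset.
\end{gather*}
This presentation is recursive and is invariant under $\gamma\cdot f_U=(\gamma\cdot f)_{\gamma U}$. We abbreviate $f_\Omega$ to $f$.

Each group $Y$ among $B,E,A,M,P$ will receive one or more homomorphisms from $B$. Its \emph{stalk} $Y_x$ at $x\in\Omega$ is the quotient obtained by killing all images of the $f_U$ with $x\notin U$. From the presentation, $B_x$ is the free product of $\Delta$, $\langle v\rangle$ and the groups
\[T_{\gamma,x}=\bigoplus_{j:\ \gamma^{-1}x\in U_j}\langle z_{\gamma,j}\rangle\qquad(\gamma\in\Gamma).\]

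\subsubsection*{Step 2: finite generation}
Let $F$ be free on symbols $w_i$, $i\in I$, which $\Gamma$ permutes. By (H), embed $F\rtimes\Gamma$ in a torsion-free finitely presented group $K_1$. Put
\[E=\langle\, B*K_1,\ t\mid tw_it^{-1}=w_i\,i\ \ (i\in I)\,\rangle.\]
The action on $B$ extends to $E$: it fixes $t$, and on $K_1$ it is conjugation by $\Gamma\le K_1$. Each $i\in I$ equals the commutator $w_i^{-1}tw_it^{-1}$. Hence $E$ is the quotient of $K_1*\langle t\rangle$ by a recursively enumerable, $\Gamma$-invariant normal subgroup.

In $B_x*K_1$, both $(w_i)$ and $(w_i\,i)$ are bases of free subgroups, as one sees by retracting to $K_1$. So $E_x$ is an HNN extension of $B_x*K_1$ over free subgroups.

\subsubsection*{Step 3: a finite presentation for a pair}
Take two copies $E^+,E^-$ of $E$ and put
\[A=\langle\, E^+*E^-\mid [f_U^+,g_V^-]=1\ \text{ whenever }U\cap V=\emptyset\,\rangle.\]
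The new relations are trivial in each stalk, so $A_x=E_x^+*E_x^-$.

Write $A=\Lambda/N$, where $\Lambda$ is the free product of two copies of $K_1*\langle t\rangle$. Then $\Lambda$ is torsion-free and finitely presented, and $N$ is recursively enumerable and $\Gamma$-invariant. Let $L=\Lambda*_N\Lambda$ be the double, and write $\lambda_1,\lambda_2\in L$ for the two copies of $\lambda\in\Lambda$. Define an equivariant surjection $\phi\colon L\to A$ by $\phi(\lambda_1)=\lambda N$ and $\phi(\lambda_2)=1$. By (H), embed $(L\rtimes\Gamma)*_\Gamma\Delta$ in a torsion-free finitely presented group $K_2$. Write $\delta'$ for the image in $K_2$ of $\delta\in\Delta$. Put
\begin{align*}
M^\circ&=\langle\, K_2\times A,\ s,\ \sigma\mid sls^{-1}=l\,\phi(l)\ \ (l\in L),\quad \sigma\delta^+\sigma^{-1}=\delta'\ \ (\delta\in\Delta)\,\rangle,\\
M&=M^\circ*\langle\tau\rangle,
\end{align*}
where $\tau$ has infinite order. The stalk $M_x^\circ$ is a double HNN extension of $K_2\times A_x$ over torsion-free subgroups, and $M_x=M_x^\circ*\langle\tau\rangle$. In particular $E_x^+*E_x^-$ embeds in $M_x^\circ$.

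The group $M$ is finitely presented, by Higman's rope trick. Indeed, replace $A$ by $\Lambda$. Impose the relations for $\sigma$ only for $\delta=a,b$, and impose $s\lambda_1s^{-1}=\lambda_1\lambda$ and $s\lambda_2s^{-1}=\lambda_2$ only for $\lambda$ in a finite generating set. These relations then hold for all $\lambda\in\Lambda$. For $\lambda\in N$ we have $\lambda_1=\lambda_2$ in $K_2$, so they force $\lambda=1$.

The action on $A$ extends to $M$: it fixes $s$ and $\tau$, on $K_2$ it is conjugation by $\Gamma\le K_2$, and $\gamma\cdot\sigma=\sigma\gamma^+$. This preserves the defining relations. Since $\sigma\gamma^+=\gamma'\sigma$ and $\gamma\cdot v^+=v^+\gamma^+$, the elements
\[s,\qquad \sigma(v^+)^{-1},\qquad \sigma^{-1}k\sigma\quad(k\in K_2)\]
are fixed. Since $\phi$ is onto, $M^\circ$ is generated by $K_2$, $s$ and $\sigma$. Therefore
\begin{equation}\label{gens}
M^\circ=\langle v^+,m_1,\dots,m_q\rangle\quad\text{for some fixed elements }m_1,\dots,m_q.
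\end{equation}

\subsubsection*{Step 4: three copies}
Define fixed elements of $M$ by
\[y_0=\tau,\qquad y_j=m_j\prod_{\nu=1}^4\big(\tau^{4j+\nu}a^+\big),\qquad W_k=\prod_{\nu=1}^4\big((a^-)^{4k+\nu}a^+\big),\]
for $1\le j\le q$ and $0\le k\le 2q+1$. Let $P$ be the quotient of the free product of copies $M^{(i)}$, $i\in\Z/3$, by the relations
\begin{equation}\label{Prel}
(e^-)^{(i)}=(e^+)^{(i+1)}\quad(e\in E),\qquad y_j^{(i)}\,W_{2j}^{(i+1)}\,W_{2j+1}^{(i+2)}=1\quad(0\le j\le q).
\end{equation}
As $E$ is finitely generated, $P$ is finitely presented. The relations are invariant, so $\Gamma$ acts on $P$.

Let $B^{(i)}\le P$ be the image of $B$ coming from $E^+$ in $M^{(i)}$, equivalently from $E^-$ in $M^{(i-1)}$. By \eqref{Prel}, the subgroup generated by $B^{(0)},B^{(1)},B^{(2)}$ contains every $y_j^{(i)}$. It therefore contains every $\tau^{(i)}$ and $m_j^{(i)}$. By \eqref{gens},
\begin{equation}\label{Pgen}
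P=\langle B^{(0)},B^{(1)},B^{(2)}\rangle.
\end{equation}
In particular $P$ is perfect, because $B$ maps into $[E,E]$.

\subsection{The stalks of $P$}
The group $P_x$ is obtained from three copies of $M_x$ by the relations \eqref{Prel}. After cyclically permuting the relators and adding the triple $(1,1,1)$, this presentation has the form of Lemma~\ref{triangle}. For each $i$, the coordinate $\rho_i$ runs exactly once through the list
\[1,\quad y_0,\dots,y_q,\quad W_0,\dots,W_{2q+1}.\]
So the three graphs $\mathcal L_i$ coincide. They have an edge $(h,g)$ from $hE_x^+$ to $hgE_x^-$ for each $h\in M_x$ and each $g$ in the list.

\begin{lem}
This graph has no cycle of length at most $4$.
\end{lem}

\begin{proof}
Suppose that $C$ is such a cycle. Consider the Bass--Serre tree of $M_x^\circ*\langle\tau\rangle$, whose edges are the elements of $M_x$. Replace each edge $(h,g)$ of $C$ by the geodesic from $hM_x^\circ$ to $hgM_x^\circ$. Its length is $8$ if $g=y_j$ with $j\ge1$, is $2$ if $g=y_0$, and is $0$ otherwise. We obtain a closed path in a tree, so every edge of one of these geodesics lies on another one.

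At a vertex of type $\langle\tau\rangle$, such a geodesic uses a pair of edges $\{k,k\tau^n\}$ with $n>0$. No exponent $n$ occurs twice in $y_0,\dots,y_q$, so this pair determines $(h,g)$. Hence two of the geodesics share at most two edges. As $8>3\cdot2$, no $y_j$ with $j\ge1$ occurs in $C$. If $(h,y_0)$ occurred, then $(h\tau,y_0)$ would be needed to cover the edge $h\tau$, then $(h\tau^2,y_0)$, and so on. So $y_0$ does not occur either.

After a translation, all edges $(h,g)$ of $C$ now have $h,g\in E_x^+*E_x^-$. The vertices of $C$ are then vertices of the Bass--Serre tree of this free product, and we repeat the argument there. The geodesic of $(h,1)$ is a single edge. The geodesic of $(h,W_k)$ has length $9$, and any of its turns at a vertex of type $E_x^-$ determines $(h,W_k)$. So no $W_k$ occurs. Thus $C$ is a cycle in a tree, which is absurd.
\end{proof}

Hence Lemma~\ref{triangle} applies to $P_x$. In particular $M_x$ embeds in $P_x$.

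\begin{lem}\label{indec}
If $P_x$ is the product of two commuting subgroups $Q$ and $R$, then one of them is trivial. In particular $P_x$ has trivial center.
\end{lem}

\begin{proof}
Work with one copy of $M_x$. For $n\ne0$, the element $\tau^n$ fixes the vertex with stabilizer $M_x$. It fixes no edge at that vertex, since it is not conjugate in $M_x$ into $M_x^\circ$. Fixed sets are convex, so $\tau^n$ fixes only this vertex. Its centralizer in $P_x$ therefore lies in $M_x$, and so equals $\langle\tau\rangle$.

Write $\tau=gh$ with $g\in Q$ and $h\in R$. Both factors commute with $\tau$, so both are powers of $\tau$. Say $g\ne1$. Then $R\le\langle\tau\rangle$. But $R$ is normalized by $M_x=M_x^\circ*\langle\tau\rangle$, so $R=1$.
\end{proof}

\begin{lem}\label{invol}
Every involution of $P_x$ is conjugate to some $z_{\gamma,0}^{(i)}$. For $j\ge1$, the involution $z_{\gamma,0}^{(i)}$ commutes with an element of order $p_j$ in $P_x$ if and only if $\gamma^{-1}x\in U_j$.
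\end{lem}

\begin{proof}
A \emph{labeling} of a group is a conjugation-invariant map from its involutions to $\Gamma$. Suppose that a group acts on a tree, or on the complex of Lemma~\ref{triangle}, and that the vertex groups of the quotient carry labelings agreeing on the edge groups. The fixed set of an element of finite order is a nonempty connected subcomplex. Hence such an element is conjugate into a vertex group, and the labelings extend to the whole group.

Give the unique involution of $T_{\gamma,x}$ the label $\gamma$. Apply this principle successively to $B_x$, $E_x$, $A_x$, $M_x$ and $P_x$, using that $K_1$, $K_2$ and the associated subgroups of the HNN extensions are torsion-free. We find that every element of finite order in $P_x$ is conjugate into some $T_{\gamma,x}^{(i)}$. We also find that $P_x$ has a labeling in which $z_{\gamma,0}^{(i)}$ has label $\gamma$.

If $z_{\gamma,0}^{(i)}$ commutes with an element of order $p_j$, it lies in a cyclic group of order $2p_j$. This group is conjugate into a copy of some $T_{\gamma',x}$. The labels give $\gamma'=\gamma$, so $\gamma^{-1}x\in U_j$. The converse is clear.
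\end{proof}

\subsection{Conclusion of the proof}
For $U$ clopen, let $P(U)$ be generated by all $f_V^{(i)}$ with $V\subset U$. Any two of the three copies of $B$ come from a common copy of $A$. So, for disjoint $U$ and $V$, the groups $P(U)$ and $P(V)$ commute, and $P(U\cup V)=P(U)P(V)$. By \eqref{Pgen} we have $P(\Omega)=P$. Thus each $P(U)$ is normal, and
\begin{equation}\label{ker}
\ker(P\to P_x)=\bigcup_{U\not\ni x}P(U).
\end{equation}

Let $H$ be the image of $P$ in $\prod_xP_x$. If $g\in P$ dies in $H$, then by \eqref{ker} every point has a clopen neighborhood $V$ such that $g$ commutes with $P(V)$. By compactness $g$ is central. Since $H$ surjects onto every $P_x$, it is centerless by Lemma~\ref{indec}. So $H=P/Z(P)$. We first prove (1) and (2) for the finitely generated group $H$.

\subsubsection*{Direct factors}
Regard elements of $H^n$ as functions on $\Omega\times[n]$, with value in $P_\xi=P_x$ at $\xi=(x,i)$. By \eqref{ker}, the set on which two elements agree is open. Let $H(U)$ consist of the elements that are trivial outside $U$. The image of $P(U)$ lies in $H(U)$, so $H^n=H(U)\times H(U^c)$. In particular $H(U)$ surjects onto $P_\xi\neq1$ for $\xi\in U$. So $U\mapsto H(U)$ is an order embedding satisfying the formulas in (1).

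Suppose that $H^n=Q\times R$. By Lemma~\ref{indec}, at each point exactly one of $Q$ and $R$ has trivial image. Both are finitely generated, so the set $U$ where $R$ vanishes and the set $U^c$ where $Q$ vanishes are open. Then $Q\le H(U)$ and $R\le H(U^c)$, which forces equality. This proves (1).

\subsubsection*{Isomorphisms}
The group $\Gamma$ acts on $H$, with $\gamma\cdot H(U)=H(\gamma U)$. A $\cP$-map is given by elements of $\Gamma$ on the pieces of a finite clopen partition. So it is induced by an isomorphism.

Conversely, let $\theta\colon H(U)\to H(V)$ be an isomorphism inducing $h\colon U\to V$. The kernel of $H(U)\to P_\xi$ is the union of the $H(U')$ with $\xi\notin U'\subset U$. Hence $\theta$ induces isomorphisms $P_\xi\to P_{h\xi}$. Let $z\in H(U)$ have value $z_{1,0}^{(0)}$ at every point of $U$, and fix $\xi\in U$. By Lemma~\ref{invol}, the value of $\theta(z)$ at $h\xi$ is $gz_{\gamma,0}^{(i)}g^{-1}$ for some $g\in P$, $\gamma$ and $i$. The same formula holds on a neighborhood of $h\xi$.

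Let $(x,k)$ be close to $\xi$, and write $h(x,k)=(y,l)$. There is then an isomorphism $P_x\to P_y$ taking $z_{1,0}^{(0)}$ to a conjugate of $z_{\gamma,0}^{(i)}$. By Lemma~\ref{invol}, the points $x$ and $\gamma^{-1}y$ lie in the same clopen sets. So $y=\gamma x$, and $h$ is a $\cP$-map. This proves (2).

\subsubsection*{Finite presentation}
Let $G$ be the universal central extension of the perfect group $H$. As $P$ is a perfect central extension of $H$, the group $G$ is also the universal central extension of $P$. The kernel $H_2(P;\Z)$ of $G\to P$ is a finitely generated abelian group, so $G$ is finitely presented.

Universal central extensions are functorial and commute with finite products. Let $G(U)\le G^n$ be the universal central extension of $H(U)$, so that $G(U)/Z(G(U))=H(U)$. A direct factor of $G^n$ is perfect and maps onto a direct factor $H(U)$ of $H^n$. It is therefore the commutator subgroup of the preimage of $H(U)$, which is $G(U)$. Finally, isomorphisms $G(U)\to G(V)$ correspond to isomorphisms $H(U)\to H(V)$. So (1) and (2) hold for $G$, and Theorem~\ref{E} is proved. \qed

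\section{Failure of stability}

We construct homeomorphisms of $n$ copies of a space, together with an invariant that distinguishes them from anything supported on $n-1$ copies. The invariant comes from a measure with values in a monoid. The method adapts Wehrung's refinement of monoids \cite{We} and a construction of Ara and Exel \cite{AE}.

A \emph{weight} on a finite set is a function to a commutative monoid. Weights are pushed forward by summing over fibers.

\begin{lem}\label{couple}
Let $Y\to Z\leftarrow Y'$ be surjections of finite sets, and let $\mu,\mu'$ be $\cM$-valued weights on $Y,Y'$ with the same pushforward. After embedding $\cM$ in a larger commutative monoid, there is a weight on $Y\times_ZY'$ with pushforwards $\mu$ and $\mu'$.
\end{lem}

\begin{proof}
We treat one point of $Z$ at a time. So we are given an equality $\sum_ia_i=\sum_jb_j$ of nonempty sums, and we seek a matrix with row sums $a_i$ and column sums $b_j$. Consider the monoid of pairs $(m,u)$, where $m\in\cM$ and $u$ is a matrix of nonnegative integers. Take the quotient by the moves
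\[(m+a_i,u)\sim(m,u+R_i),\qquad (m+b_j,u)\sim(m,u+C_j),\]
where $R_i$ and $C_j$ are the indicator matrices of a row and of a column. The matrix units have the required sums, so it remains to show that $\cM$ embeds.

The pairs with $u_{ij}=r_i+c_j$ for some integers $r_i,c_j$ form a set closed under the moves in both directions. For such a pair we can choose $r_i,c_j\ge0$, because $\min r_i+\min c_j\ge0$. Assign to it the value $m+\sum r_ia_i+\sum c_jb_j$. Two choices differ by $(r_i,c_j)\mapsto(r_i+k,c_j-k)$, so the value is well defined. The moves preserve it, and $(m,0)$ has value $m$.
\end{proof}

Let $D$ be the free abelian group on $e_2,e_3,\dots$, and let $D_m=\langle e_n:n\le m\rangle$, so that $D_0=D_1=0$. Let $\cM_0=\bigsqcup_{m\ge0}D/D_m$, with its evident graded addition. It contains $D$ in degree $0$. Write $\epsilon$ for the zero class in degree $1$. For $\alpha\in D$,
\begin{equation}\label{stab}
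m\epsilon+\alpha=m\epsilon\iff \alpha\in D_m.
\end{equation}

A \emph{measure} is a finitely additive function on clopen sets. A measure on $\Theta$ is extended to $\Theta\times[n]$ by using it on each sheet.

\begin{prop}\label{system}
There are a computable profinite set $\Theta$, uniformly computable homeomorphisms $\alpha_n$ of $\Theta\times[n]$ for $n\ge2$, a measure $\mu$ on $\Theta$ with values in a commutative monoid $\cM\supset\cM_0$, and $D$-valued measures $\nu_n$ on $\Theta\times[n]$, such that
\[\mu(\Theta)=\epsilon,\qquad \nu_n(\Theta\times[n])=e_n,\qquad \mu(\alpha_nU)=\mu(U)+\nu_n(U)\ \text{ for all clopen }U.\]
\end{prop}

\begin{proof}
We work in stages. At stage $k$ we have a finite set $\Theta_k$ with a weight $\mu$ of total $\epsilon$. For each $n\ge2$ we have a $D$-valued weight $\nu_n$ on $\Theta_k\times[n]$ of total $e_n$, and surjections $s_n,r_n\colon\Theta_k\times[n]\to Y_n$ such that
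\begin{equation}\label{inv}
(r_n)_*\mu=(s_n)_*(\mu+\nu_n).
\end{equation}
Initially $\Theta_0$ and all $Y_n$ are points, and \eqref{inv} reads $n\epsilon=n\epsilon+e_n$. Each step treats one value of $n$, following a computable schedule in which every value recurs infinitely often.

To treat $n$, let $Y'=\{(y,y'):s_n(y)=r_n(y')\}$, with projections $\pi_1,\pi_2$ to $\Theta_k\times[n]$. By Lemma~\ref{couple}, $Y'$ carries a weight $\omega$ with pushforwards $\mu+\nu_n$ and $\mu$. Choose a $D$-valued weight $\nu'$ on $Y'$ with $(\pi_1)_*\nu'=\nu_n$. Consider the $n$ sets $\pi_1^{-1}(\Theta_k\times\{i\})$, weighted by $\omega-\nu'$, and the $n$ sets $\pi_2^{-1}(\Theta_k\times\{i\})$, weighted by $\omega$. Each surjects onto $\Theta_k$ with pushforward $\mu$.

Let $\Theta_{k+1}$ be the fiber product of these $2n$ sets over $\Theta_k$. By repeated use of Lemma~\ref{couple}, it carries a weight $\mu$ with these $2n$ pushforwards. Its coordinates give surjections $s',r'\colon\Theta_{k+1}\times[n]\to Y'$ with $s'_*\mu=\omega-\nu'$ and $r'_*\mu=\omega$. Both $\pi_1s'$ and $\pi_2r'$ are the projection to $\Theta_k\times[n]$.

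Replace $(Y_n,s_n,r_n)$ by $(Y',s',r')$, and $\nu_n$ by a $D$-valued lift of $\nu'$ along $s'$. For $m\ne n$, compose $s_m$ and $r_m$ with the projection, and lift $\nu_m$ arbitrarily. Then \eqref{inv} persists. The new data project to the old, using the natural map $Y'\to Y_n$.

Let $\Theta=\varprojlim\Theta_k$, and let $\cM$ be the union of the monoids used. In the limit, $s_n$ and $r_n$ are continuous surjections $\Theta\times[n]\to\varprojlim Y_n$. They are injective, because every projection to $\Theta_k\times[n]$ factors through each of them. Put $\alpha_n=r_n^{-1}s_n$. The required identity is \eqref{inv}. The finite sets and maps do not depend on the weights, and they are computable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\cP_0$ consist of the matrix entries of the $\alpha_n$. These are the partial homeomorphisms $\beta$ of $\Theta$ defined by $\alpha_n(x,i)=(\beta x,j)$ for fixed $n,i,j$. Let $F_n$ be the group of $\cP_0$-maps of $\Theta\times[n]$ onto itself. By Proposition~\ref{system}, each $h\in F_n$ satisfies $\mu(hU)\in\mu(U)+D$ for all clopen $U$. Indeed, this property passes to restrictions, inverses, composites and finite disjoint unions.

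If $U$ lies in one sheet, the element $\nu_h(U)\in D$ with $\mu(hU)=\mu(U)+\nu_h(U)$ is unique. To see this, add the measure of the rest of the sheet and use \eqref{stab} with $m=1$. By uniqueness, $\nu_h$ extends to a measure, $\nu_{\alpha_n}=\nu_n$, and $\nu_{gh}(U)=\nu_g(hU)+\nu_h(U)$. So
\[\chi\colon F_n\to D,\qquad \chi(h)=\nu_h(\Theta\times[n]),\]
is a homomorphism, compatible with the inclusions $F_{n-1}\le F_n$. We have $n\epsilon+\chi(h)=n\epsilon$, so $\chi(F_n)\subset D_n$ by \eqref{stab}. Hence the $e_n$-coordinate $\chi_n\colon F_n\to\Z$ vanishes on $F_{n-1}$, whereas $\chi_n(\alpha_n)=1$.

Apply Theorem~\ref{E} to $\Omega=\Theta\times C$, where $C$ is the Cantor set, and to the maps $\beta\times\mathrm{id}_C$ with $\beta\in\cP_0$. Fix $n\ge2$. An automorphism of $G^n$ induces an element of $F_n$ on the slice over each $c\in C$. Applying $\chi_n$ gives a homomorphism $\chi_{n,c}\colon\Aut(G^n)\to\Z$ that vanishes on $\Aut(G^{n-1})$.

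Choose disjoint clopen sets $C_1,\dots,C_N\subset C$ and points $c_k\in C_k$. Let $\theta_k$ be an automorphism of $G(\Theta\times C_k\times[n])$ inducing $\alpha_n\times\mathrm{id}$, extended by the identity on the complementary factor. The $\theta_k$ commute, and $\chi_{n,c_k}(\theta_l)=\delta_{kl}$. So there is a split surjection $\Aut(G^n)\to\Z^N$ that is trivial on $\Aut(G^{n-1})$. For $i\ge1$, the cokernel of $H_i(\Aut(G^{n-1}))\to H_i(\Aut(G^n))$ therefore surjects onto $H_i(\Z^N)=\Lambda^i\Z^N$. As $N$ is arbitrary, the theorem follows.
\end{proof}

\section{Tools for stability}

Let $\oplus$ be $\times$ or $*$, and fix a group $X\ne1$. For a group $Q$, define a simplicial complex $S(Q)$ as follows. A vertex is a pair $(f,H)$, where $f\colon X\to Q$ is injective and $Q=f(X)\oplus H$. Vertices $(f_i,H_i)$ span a simplex if, for some $H$,
\[Q=H\oplus f_0(X)\oplus\dots\oplus f_p(X)\quad\text{and}\quad H_i=H\oplus\bigoplus_{j\ne i}f_j(X).\]
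The link of this simplex is $S(H)$.

\begin{prop}[Randal-Williams--Wahl]\label{crit}
Let $Q_n=A\oplus X^{\oplus n}$ and $c\ge0$. Suppose that, for all $n>c$:
\begin{enumerate}
\item[(i)] $H\oplus X\cong Q_n$ implies $H\cong Q_{n-1}$;
\item[(ii)] $S(Q_n)$ is $\lfloor(n-c-2)/2\rfloor$-connected.
\end{enumerate}
Then $H_i(\Aut Q_n)\to H_i(\Aut Q_{n+1})$ is surjective for $n\ge2i+c$ and bijective for $n\ge2i+c+1$.
\end{prop}

This is \cite[\S1, Proposition 2.9, Theorems 2.10 and 3.1]{RW}, applied at the pair $(Q_c,X)$; compare \cite[\S\S1--2]{GW}. Stabilization by $X_1\oplus X_2$ is a composite of stabilizations by $X_1$ and by $X_2$. So in Theorems~\ref{C} and \ref{D} we may assume that $X$ is indecomposable, using Grushko's theorem in the second case.

As usual, $(-1)$-connected means nonempty, and lower connectivity is no condition. A complex is \emph{weakly Cohen--Macaulay} (wCM) of dimension $m$ if it is $(m-1)$-connected and links of $p$-simplices are $(m-p-2)$-connected. We use four standard facts.

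\begin{enumerate}
\item[(T1)] Let $Y\subset K$ be a full subcomplex. If $Y\cap\Lk\sigma$ is $(d-p-1)$-connected for every $p$-simplex $\sigma$ with no vertex in $Y$, then $(K,Y)$ is $d$-connected \cite[\S2]{GRW}.
\item[(T2)] Let $Z$ be a subcomplex of a product $K\times L$ of simplicial complexes. If the fiber of $Z\to K$ over each open $p$-simplex is $(d-p-1)$-connected, then this map is $d$-connected. (Coning off the fibers attaches, up to homotopy, only cells of dimension greater than $d$.)
\item[(T3)] Let $f\colon P\to Q$ be a map of posets. If all $f^{-1}(Q_{\ge q})$, or all $f^{-1}(Q_{\le q})$, are $d$-connected, then $P$ is $d$-connected if and only if $Q$ is \cite{Bj}.
\item[(T4)] Let $\pi\colon S\to U$ be a surjective simplicial map that is injective on each simplex. Suppose that the simplices over each simplex $\sigma$ form the join of sets of vertices, one set over each vertex of $\sigma$. If $U$ is wCM of dimension $m$, and $\pi(\Lk\tau)$ is wCM of dimension $m-p-2$ for every $p$-simplex $\tau$ of $S$, then $S$ is $\lfloor m/2-1\rfloor$-connected \cite[Theorem 3.6]{HW}.
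\end{enumerate}

\section{Direct products: proof of Theorem~\ref{C}}

Fix a nontrivial, finitely generated, directly indecomposable group $X$. A \emph{frame} is an embedding $X^r\to Q$ onto a direct factor. Equivalently, it is a split injection with normal image.

\subsection{An exchange lemma}
Put $\bar Q=Q/Z(Q)$. Write $f\equiv g$ if two homomorphisms to $Q$ agree modulo $Z(Q)$; they then agree on commutators. The pointwise product of homomorphisms with commuting images is written $f+g$. A homomorphism is \emph{central} if its image is central.

An endomorphism $e$ of $Q$ is \emph{normal} if it commutes with all inner automorphisms. It then preserves the center, and $y\,e(y)^{-1}$ centralizes $e(Q)$ for every $y$. It follows that $1-e\colon y\mapsto y\,e(y)^{-1}$ is a normal endomorphism, and that
\[e[x,y]=[ex,ey]=[ex,y]=[x,ey].\]
So normal endomorphisms restrict to commuting idempotents on $[Q,Q]$, and two of them are $\equiv$ exactly when they agree there. Their classes therefore form a Boolean algebra $\cB(Q)$ of projections onto direct factors of $\bar Q$. If $ef\equiv0$, then $e(Q)$ and $f(Q)$ commute. Since projections onto direct factors are normal, $\cB(Q_1\times Q_2)=\cB(Q_1)\times\cB(Q_2)$.

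Let $R\subset\operatorname{End}(X_{ab})$ be the subring generated by the maps induced by endomorphisms of $X$ that preserve the center. The central endomorphisms induce a two-sided ideal $I\subset R$. Both $R$ and $R/I$ are finitely generated as abelian groups.

\begin{lem}
$\cB(X)$ is finite.
\end{lem}

\begin{proof}
There is a Boolean homomorphism from $\cB(X)$ to the idempotents of a commutative subring of $R/I$, and these are finite in number. Suppose that $e$ maps to $0$. After adding a central endomorphism to $e$, we have $e(X)\le[X,X]$, and so $e^3=e^2$. Then $e^2$ is the projection onto a direct factor, so $e\equiv e^2\in\{0,1\}$. Thus the kernel is finite too.
\end{proof}

Let $\iota\colon X\to X^r$ and $\pi\colon X^r\to X$ be the first inclusion and projection. We use the same letters for the corresponding column and row over $R$. A column is \emph{unimodular} if its entries generate $R$ as a left ideal. The rings $R$ and $R/I$ have stable rank at most $2$. For $r\ge3$ this gives the following facts \cite[Theorems 4.2 and 11.1]{Ba}, \cite{Va}.
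\begin{enumerate}
\item[(a)] If $(w,y)\in R^r\times R$ is unimodular, then $w+sy$ is unimodular for some $s\in R^r$.
\item[(b)] A unimodular $w\in R^r$ congruent to $\iota$ modulo $I$ is carried to $\iota$ by an element of $\GL_r(R)$ congruent to $1$ modulo $I$.
\item[(c)] Commutators in $\GL_r(R/I)$ are products of elementary matrices, and so lift to $\GL_r(R)$.
\end{enumerate}

\begin{lem}[Exchange]\label{exch}
Let $Q=X^r\times N$ with $r\ge3$, and let $v\colon X\to Q$ be a frame. After a change of coordinates by an automorphism of $X^r$, the subgroup $1\times X^{r-1}$ lies in a direct complement of $v(X)$.
\end{lem}

\begin{proof}
\emph{Step 1: lifting permutations.} The atoms of $\cB(X^r)$ decompose $\bar X^r$ as a finite product of subgroups, which we call \emph{blocks}. They are the blocks of $\bar X$ in the $r$ coordinates. Call an isomorphism between blocks \emph{admissible} if it and its inverse, extended trivially over the other blocks, lift to endomorphisms of $X^r$. Admissible isomorphisms form a groupoid, which contains the identifications between coordinates.

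Let $\cW_r$ be the group of automorphisms of $\bar X^r$ that permute the blocks by admissible isomorphisms. It is a finite product of wreath products $H_j\wr\Sigma_{rm_j}$, with $H_j$ and $m_j\ge1$ independent of $r$. As $r\ge3$, the subgroup $\cW_{r-1}$ acting on the last $r-1$ coordinates surjects onto the abelianization of $\cW_r$.

Every $\theta\in\cW_r$ lifts to an endomorphism of $X^r$, namely the sum of lifts of its components; these have commuting images. The lift is unique up to central homomorphisms, so we get a homomorphism $\cW_r\to\GL_r(R/I)$. Any lift is bijective on the commutator subgroup, because $\theta^{-1}$ also lifts. If $\theta\in[\cW_r,\cW_r]$, then by (c) some lift is also bijective on the abelianization. That lift is an automorphism.

\emph{Step 2: normalizing modulo the center.} Let $i\colon X^r\to Q$ and $p\colon Q\to X^r$ be the inclusion and projection, and let $\phi\colon Q\to X$ satisfy $\phi v=1$. Put $a=pv$ and $b=\phi i$. Then $e=ba$ is a normal endomorphism of $X$.

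An atom $\eta$ of $\cB(X)$ gives an atom $v\eta\phi$ of $\cB(Q)$. This atom is either orthogonal to $ip$, or equals $i\eta'p$ for an atom $\eta'$ of $\cB(X^r)$. In the first case $a$ kills the block of $\eta$. In the second, $a$ maps it isomorphically onto the block of $\eta'$, with inverse induced by $b$. Viewing $\bar X$ as the first coordinate, this isomorphism is admissible, with lifts given by $a\eta$ and $b\eta'$. The map $e$ induces the projection onto the blocks of the second kind.

As there are finitely many blocks, this partial admissible bijection extends to a total one. So some $\theta\in\cW_r$ satisfies $\theta\bar a=\iota\bar e$. Multiplying on the left by an element of $\cW_{r-1}$, we may take $\theta\in[\cW_r,\cW_r]$. By Step 1 we may change coordinates so that $a\equiv\iota e$. This does not change $e$.

\emph{Step 3: normalizing on the abelianization.} Regard $a$ as a column and $b$ as a row over $R$. Put $e'=1-e$ and $w_0=a+\iota e'$. Then $w_0$ is congruent to $\iota$ modulo $I$. So $c=1-\pi w_0$ and $c'=c(1-b\iota)$ lie in $I$. Since $bw_0+(1-b\iota)e'=1$, we have
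\[1=(\pi+cb)w_0+c'e'.\]
By (a), some $w=w_0+sc'e'$ is unimodular. By (b), $gw=\iota$ for some $g\in\GL_r(R)$ congruent to $1$ modulo $I$. The matrix $g$ is induced by an automorphism of $X^r$ that is $\equiv1$, and we change coordinates by it. We still have $a\equiv\iota e$. Moreover, with $u=\pi g(\iota+sc')\in R$, we now have
\[\pi a+ue'=1\quad\text{on }X_{ab}.\]

\emph{Step 4: a retraction.} Let $q\colon Q\to Q$ be the coordinate projection that kills $1\times X^{r-1}$. Then $qv\equiv v$, so $\phi qv+z=1$ for a central endomorphism $z$ of $X$. It factors through a map $\bar z\colon X_{ab}\to Z(X)$. On abelianizations define
\[\lambda=\pi p+u\phi(1-ip)\colon Q\to X_{ab}.\]
This kills $1\times X^{r-1}$, and $\lambda v$ is the abelianization map by Step 3. So $\psi=\phi q+\bar z\lambda$ is a homomorphism $Q\to X$ that kills $1\times X^{r-1}$ and satisfies $\psi v=1$. Its kernel is the required complement.
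\end{proof}

\begin{cor}\label{cancel}
If $r\ge3$ and $H\times X\cong N\times X^r$, then $H\cong N\times X^{r-1}$.
\end{cor}

\begin{proof}
Write $Q=X^r\times N=V\times H$ with $V\cong X$. By Lemma~\ref{exch}, after changing coordinates, $Q=V\times W\times C$, where $W$ is the last coordinate of $X^r$. Then $H\cong W\times C\cong V\times C\cong Q/W$.
\end{proof}

\subsection{Connectivity}
Let $L=(u_\ell)$ be a family of homomorphisms $X\to Q$, with repetitions allowed. Let $U(Q,L)$ be the complex whose simplices are the sets of indices $\{\ell_0,\dots,\ell_p\}$ for which the $u_{\ell_j}$ are the coordinates of a frame $X^{p+1}\to Q$. Say that $L$ has \emph{rank at least $r$} if there is a frame $f\colon X^r\to Q$ such that $fh$ occurs in $L$ for every frame $h\colon X\to X^r$. Write $U(Q)$ when $L$ lists each frame $X\to Q$ once.

\begin{prop}\label{Uconn}
If $L$ has rank at least $r\ge2d+4$, then $U(Q,L)$ is $d$-connected.
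\end{prop}

\begin{proof}
We induct on $d$, the case $d=-1$ being clear. Let $L'$ consist of the members of $L$ of the form $fh$, with $h$ a frame in $X^{r-1}\times1$. The full subcomplex $Y=U(Q,L')$ lies in the star of a vertex representing the last coordinate of $f$. So it suffices to verify (T1).

Let $\sigma$ be a $p$-simplex with no vertex in $Y$, where $p\le d$. Let $V\le Q$ be the image of its frame. We claim that $Y\cap\Lk\sigma=U(Q/V,L')$, where the members of $L'$ are composed with the quotient map. One inclusion is clear. Conversely, suppose that some members of $L'$ form a frame in $Q/V$. Their images generate a normal subgroup $V'$. Each image meets $V$ trivially and so commutes with $V$. Writing $Q=V\times H$, their $V$-components are therefore central, so the images commute with each other. They thus define an embedding onto $V'$, and a retraction factoring through $Q/V$ gives $V'$ a complement containing $V$. This proves the claim.

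Apply Lemma~\ref{exch} $p+1$ times, starting with $f|_{X^{r-1}}$ and dividing by one vertex of $\sigma$ each time. This is allowed because $r-1-p\ge3$. We obtain a frame $X^{r-p-2}\to X^{r-1}$ whose composite to $Q/V$ is a frame. So $L'$ has rank at least $r-p-2\ge2(d-p-1)+4$ in $Q/V$. By induction, $Y\cap\Lk\sigma$ is $(d-p-1)$-connected.
\end{proof}

The next proof is a nerve argument in the style of \cite{MK}.

\begin{prop}\label{Sconn}
If $Q$ has a direct factor $X^r$ with $r\ge2d+4$, then $S(Q)$ is $d$-connected.
\end{prop}

\begin{proof}
We induct on $d$, the case $d=-1$ being clear. By Corollary~\ref{cancel}, a complement of a frame $X^k\to Q$ with $k\le d+2$ has a direct factor $X^{r-k}$.

Write the vertices of $S(Q)$ as pairs $(v,\phi)$, where $v$ is a frame and $\phi v=1$. They span a simplex exactly when $\phi_iv_j$ is trivial for $i\ne j$. For a simplex $\sigma$ of $U(Q)$ with image $V$, let $S_\sigma\subset S(Q)$ be the full subcomplex on the vertices with $\phi(V)=1$. Put
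\[Z=\bigcup_\sigma\sigma\times S_\sigma\subset U(Q)\times S(Q).\]
Over a $q$-simplex of $S(Q)$ with complement $H$, the fiber of $Z$ is $U(H)$. This is $(d-q-1)$-connected by Proposition~\ref{Uconn}. So $Z\to S(Q)$ is $d$-connected by (T2). It remains to factor this map through a $d$-connected space.

Let $\sigma$ have dimension $p\le d+1$, and write $Q=V\times H$. Then $S(H)$ is a full subcomplex of $S_\sigma$. Projecting $v$ to $H$ gives a retraction $\tau\mapsto\bar\tau$ of $S_\sigma$ onto $S(H)$. For a $q$-simplex $\tau$ with no vertex in $S(H)$, we have $S(H)\cap\Lk\tau=\Lk_{S(H)}\bar\tau$. This is $(d-p-q-1)$-connected by induction, since $r-p-q-2\ge2(d-p-q-1)+4$. By (T1), the pair $(S_\sigma,S(H))$ is $(d-p)$-connected.

If $p\ge1$, then $r-p-1\ge2(d-p)+4$. So $S(H)$ is $(d-p)$-connected by induction, and hence so is $S_\sigma$. If $p=0$, then $S(H)$ is the link of the vertex $(\sigma,H)$ of $S(Q)$. Let $\hat S_\sigma$ be the union of $S_\sigma$ with the star of that vertex. It is obtained from $S_\sigma$ by coning off $S(H)$, so it is $d$-connected.

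Let $\hat Z\subset U(Q)\times S(Q)$ be the union of $Z$ with the sets $\sigma\times\hat S_\sigma$ for all vertices $\sigma$. By (T2), $\hat Z\to U(Q)$ is $(d+1)$-connected. So $\hat Z$ is $d$-connected by Proposition~\ref{Uconn}, and $Z\to S(Q)$ factors through it.
\end{proof}

Corollary~\ref{cancel} and Proposition~\ref{Sconn} verify the hypotheses of Proposition~\ref{crit} with $c=2$. This proves Theorem~\ref{C}. \qed

\section{Free products: proof of Theorem~\ref{D}}

We follow the outline of \cite{HW}, with marked trees in place of sphere systems. Fix a nontrivial finitely generated group $X$ that is not a proper free product; $X=\Z$ is allowed. Let $K$ be finitely generated, with Grushko decomposition $G_1*\dots*G_k*F_m$. Let $n(K)$ be the number of factors isomorphic to $X$, so that $n(K)=m$ if $X=\Z$. Uniqueness of this decomposition gives condition (i) of Proposition~\ref{crit}. With $c=1$, it remains to prove that $S(K)$ is $\lfloor(n(K)-3)/2\rfloor$-connected.

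\subsection{Marked splittings}
Let $J$ be a finite set. A \emph{$J$-marked splitting} of $K$ is a $K$-tree without inversions, with trivial edge stabilizers and finite quotient, together with vertices $x_j$ for $j\in J$. We attach a \emph{leg} at $gx_j$ for each $(g,j)\in K\times J$. We require every vertex with trivial stabilizer to have valence at least $3$, counting legs. Splittings are taken up to equivariant isomorphism preserving each $x_j$. Write $T\ge T'$ if $T'$ is obtained from $T$ by collapsing orbits of edges.

Collapse maps are unique. A splitting with $p+1$ orbits of edges has $p+1$ distinct one-edge collapses, and is determined by them. For $J=\emptyset$ this is standard. For $J\neq\emptyset$, each edge partitions the set consisting of the legs and the conjugates of the $G_i$. The valence condition implies that every half-tree contains a leg, and that distinct edges give distinct partitions. The splitting is the tree dual to these partitions.

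Let $y$ run over representatives of the vertex orbits of a splitting $\sigma$. Let $K_y$ be the stabilizer of $y$, and let $J_y$ be a set of representatives of the $K_y$-orbits of edges and legs at $y$. Blowing up vertices gives an isomorphism of posets
\begin{equation}\label{blow}
\{T:T\ge\sigma\}\cong\prod_y\{J_y\text{-marked splittings of }K_y\}.
\end{equation}
Let $\cO(K,J)$ be the poset of splittings whose nontrivial vertex stabilizers are the conjugates of the $G_i$. Under \eqref{blow}, $\cO(K,J)_{\ge\sigma}$ corresponds to $\prod_y\cO(K_y,J_y)$.

\begin{lem}\label{contr}
If $K$ has a $J$-marked splitting, then $\cO(K,J)$ is contractible. Hence $\cO(K,J)_{\ge\sigma}$ is contractible for every splitting $\sigma$.
\end{lem}

\begin{proof}
We induct on $|J|$. The initial cases are $K=1$ with $|J|=3$, $K=\Z$ with $|J|=1$, and otherwise $J=\emptyset$. In these cases the poset is a point or the spine of the outer space of $K$, which is contractible \cite{CV,GL}.

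Forgetting a mark, and erasing any resulting bivalent vertex with trivial stabilizer, gives a poset map $\cO(K,J\sqcup\{j\})\to\cO(K,J)$. An element over $T$ is specified by the vertex, edge or leg of $T$ at which the new leg $(1,j)$ is attached. So the fiber is the face poset of a tree with legs, which is contractible. Pushing the attaching cell forward along collapses deformation retracts the preimage of $\cO(K,J)_{\ge T}$ onto this fiber. Now apply (T3).
\end{proof}

For $J\ne\emptyset$, let $C(K,J)$ be the simplicial complex whose simplices are the following splittings with at least one edge.
\begin{itemize}
\item If $X=\Z$: those whose quotient graph has a single vertex, called the center.
\item If $X\ne\Z$: those whose quotient graph is a star, with all marks at the center and with all other vertex groups isomorphic to $X$.
\end{itemize}
By \eqref{blow}, the link of a $p$-simplex with center $y$ is $C(K_y,J_y)$. Here $n(K_y)=n(K)-p-1$ and $|J_y|\ge2$.

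\begin{prop}\label{Cconn}
Let $n=n(K)$. If $n\ge2$ or $|J|\ge2$, then $C(K,J)$ is wCM of dimension $n-1$.
\end{prop}

\begin{proof}
By the description of links, it suffices to show that $C=C(K,J)$ is $(n-2)$-connected when $n\ge1$. Write $\cO=\cO(K,J)$, and identify $C$ with its poset of simplices. Consider
\[\mathcal Z=\{(\sigma,T):\sigma\le T\}\subset C^{op}\times\cO.\]
This is upward closed. So for either projection, the preimage of the set of elements below a given element deformation retracts onto the fiber over that element. The fiber over $\sigma$ is $\cO_{\ge\sigma}$, which is contractible by Lemma~\ref{contr}. By (T3), it suffices to show that $\mathcal Z$ is $(n-2)$-connected. The fiber over $T$ is $C_{\le T}$.

Suppose that $X=\Z$. Then $C_{\le T}$ is the complex of sets of edges of the graph $K\backslash T$ whose removal leaves it connected. This is the independence complex of a cographic matroid of rank $n$, so it is $(n-2)$-connected. As $\cO$ is contractible, (T3) finishes this case.

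Suppose that $X\ne\Z$. Then $C_{\le T}$ is the full simplex, possibly empty, on the unmarked leaves of $K\backslash T$ with group isomorphic to $X$. Let $\cO'=\cO'(K,J)$ be the upward closed subposet where this simplex is nonempty. By (T3) applied to $\mathcal Z\to\cO'$, it suffices to show that $\cO'$ is $(n-2)$-connected. By (T3) applied to $\cO'\to\cO$, it suffices to show that $\cO'\cap\cO_{\ge T}$ is $(n-2)$-connected for every $T\in\cO$.

If $T\in\cO'$, this poset is a cone. Otherwise, let $y_1,\dots,y_n$ represent the orbits of vertices with stabilizer isomorphic to $X$. Our hypotheses give $|J_{y_i}|\ge2$. So $\cO'(K_{y_i},J_{y_i})$ is nonempty: put all its legs on one new vertex with trivial stabilizer. Under \eqref{blow}, $\cO'\cap\cO_{\ge T}$ consists of the tuples whose $y_i$-coordinate lies in $\cO'(K_{y_i},J_{y_i})$ for at least one $i$. All factors $\cO(K_y,J_y)$ are contractible. So this union is homotopy equivalent to the join of the $n$ nonempty spaces $\cO'(K_{y_i},J_{y_i})$, which is $(n-2)$-connected.
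\end{proof}

\subsection{Conclusion of the proof}
Let $n=n(K)$. The required connectivity of $S(K)$ is clear for $n\le1$, so assume $n\ge2$.

A simplex of $S(K)$ is a decomposition $K=H*f_0(X)*\dots*f_p(X)$. If $X\ne\Z$, associate to it the Bass--Serre tree of the star with center $H$ and leaves $f_i(X)$. If $X=\Z$, use the rose with vertex group $H$ and stable letters $f_i(1)$. In both cases mark the vertex given by the coset $H$. This defines a simplicial map $\pi\colon S(K)\to C(K,\{*\})$ that is injective on each simplex.

Let $\sigma$ be a simplex of $C(K,\{*\})$ with marked vertex $x$. A lift of $\sigma$ amounts to an independent choice for each orbit of edges. One chooses an edge $[x,x']$ in that orbit. If $X\ne\Z$, one also chooses an isomorphism $f_i$ from $X$ onto the stabilizer of $x'$. If $X=\Z$, one chooses an element $f_i(1)$ carrying $x$ to $x'$. By Bass--Serre theory, all such choices give free product decompositions. The group $H_i$ is the stabilizer of the marked vertex in the $i$th one-edge collapse, so it does not depend on the choices. Hence $\pi$ is surjective and satisfies the join condition of (T4).

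Let $\tau$ be a $p$-simplex of $S(K)$ with complement $H$, so that $\Lk\tau=S(H)$ and $n(H)=n-p-1$. We need $\pi(\Lk\tau)$ to be wCM of dimension $n-p-3$. This is no condition unless $n(H)\ge2$. In that case $\pi|_{\Lk\tau}$ factors as
\[S(H)\twoheadrightarrow C(H,\{*\})\hookrightarrow C(H,J_x)=\Lk\pi(\tau),\]
where the second map places all the marks at the given marked vertex. So $\pi(\Lk\tau)\cong C(H,\{*\})$, which is wCM of dimension $n-p-2$ by Proposition~\ref{Cconn}.

By (T4) with $m=n-1$, the complex $S(K)$ is $\lfloor(n-3)/2\rfloor$-connected. This proves Theorem~\ref{D}. \qed

\begin{thebibliography}{GRW}
\bibitem[AE]{AE} P. Ara and R. Exel, \emph{Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions}, Adv. Math. 252 (2014).
\bibitem[Ba]{Ba} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES 22 (1964).
\bibitem[BM]{BM} G. Baumslag and C. F. Miller III, \emph{Some odd finitely presented groups}, Bull. London Math. Soc. 20 (1988).
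\bibitem[BMS]{BMS} G. Baumslag, A. G. Myasnikov and V. Shpilrain, \emph{Open problems in combinatorial group theory}, online list, \texttt{shpilrain.ccny.cuny.edu/gworld/problems/probFP.html}.
\bibitem[Bj]{Bj} A. Bj\"orner, \emph{Nerves, fibers and homotopy groups}, J. Combin. Theory Ser. A 102 (2003).
\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CDI]{CDI} I. Chifan, D. Drimbe and A. Ioana, \emph{Property (T) groups with arbitrarily long direct product decompositions}, arXiv:2612.06551.
\bibitem[Ch]{Ch} M. Chiodo, \emph{On torsion in finitely presented groups}, Groups Complex. Cryptol. 6 (2014); arXiv:1107.1489.
\bibitem[CDG]{CDG} G. Collinet, A. Djament and J. T. Griffin, \emph{Stabilit\'e homologique pour les groupes d'automorphismes des produits libres}, Int. Math. Res. Not. (2013), 4451--4476.
\bibitem[CV]{CV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986), 91--119.
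\bibitem[GRW]{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).
\bibitem[GW]{GW} G. Gandini and N. Wahl, \emph{Homological stability for automorphism groups of RAAGs}, Algebr. Geom. Topol. 16 (2016), 2421--2441.
\bibitem[GL]{GL} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. London Math. Soc. 94 (2007).
\bibitem[HW]{HW} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. 155 (2010), 205--269.
\bibitem[Hi]{Hi} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).
\bibitem[Me]{Me} D. Meier, \emph{Non-Hopfian groups}, J. London Math. Soc. (2) 26 (1982), 265--270.
\bibitem[MK]{MK} B. Mirzaii and W. van der Kallen, \emph{Homology stability for unitary groups}, Doc. Math. 7 (2002).
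\bibitem[RW]{RW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017); arXiv:1409.3541. The direct product conjecture is Conjecture 5.16 in the version cited by \cite{GW}.
\bibitem[TJ]{TJ} J. M. Tyrer Jones, \emph{Direct products and the Hopf property}, J. Austral. Math. Soc. 17 (1974).
\bibitem[Va]{Va} L. N. Vaserstein, \emph{On the stabilization of the general linear group over a ring}, Math. USSR-Sb. 8 (1969).
\bibitem[We]{We} F. Wehrung, \emph{Embedding simple commutative monoids into simple refinement monoids}, Semigroup Forum 56 (1998).
\end{thebibliography}

\end{document}
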